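\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{An h-principle for non-loose Legendrians and Cohn localisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda\subset\RR^{2n+1}$, $n\ge 11$, be a closed connected spin Legendrian with vanishing Maslov class and fundamental group $\pi$. To each matrix $\Sigma$ over $\ZZ[\pi]$ we associate a Legendrian $\Lambda_\Sigma$, formally isotopic to $\Lambda$, by stabilising several sheets of the front simultaneously. We prove that the Legendrian isotopy class of $\Lambda_\Sigma$ depends only on the ring obtained from $\ZZ[\pi]$ by universally inverting $\Sigma$. The isotopies are constructed in the given dimension. For a standard $\Lambda$, which exists for every finitely presented group, this ring is a complete invariant of the family, and $\Lambda_\Sigma$ is loose only when the ring is zero.
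\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Throughout, $\Lambda$ is a closed connected Legendrian in a cooriented contact manifold of dimension $2n+1$. We regard Legendrians as parametrised embeddings and write $\simeq$ for Legendrian isotopy. Standard contact space is $\RR^{2n+1}=J^1\RR^n$, with coordinates $(x,p,z)$ and contact form $dz-p\,dx$. The \emph{front} of a Legendrian is its projection to $(x,z)$-space.

There are two kinds of general tools for the isotopy problem when $n\ge2$. Murphy's h-principle \cite{Mu} produces isotopies: loose Legendrians which are formally isotopic are Legendrian isotopic. Legendrian contact homology and microlocal sheaf theory obstruct isotopies. Since these invariants vanish for loose Legendrians, the two tools do not combine into a classification of anything non-loose.

Non-loose Legendrians can be constructed in abundance. For instance, Dimitroglou Rizell \cite{DR} builds them by ambient surgery on spheres in $\Lambda$, and computes the resulting Chekanov--Eliashberg algebra from data on $\Lambda$. The introduction of that paper points out that no h-principle is known to produce non-loose Legendrians. In particular, one lacks methods for turning an equality of non-vanishing invariants into a Legendrian isotopy.

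We give such a method, and use it to classify an infinite family of non-loose Legendrians by an algebraic invariant.

\subsection{Results}

\subsubsection{Loosening along a box}
Consider all sheets of a front that lie over a small ball and between two heights. Squeeze them together and insert the same zigzags into all of them. We call this \emph{loosening}; see Section \ref{sec:loosening}. Loosening a single sheet gives a loose Legendrian. Loosening several sheets usually does not, since the zigzags of one sheet obstruct those of the next.

Let $U$ be a closed connected hypersurface in $\RR^{n-2}$. A \emph{chart} for $\Lambda$ is a Darboux chart in which $\Lambda$ is generated by the family of linear height functions on $U$; see Definition \ref{def:chart}. Its \emph{group} is $\pi=\pi_1(U)$. In a chart, any Morse function on $U$ can be displayed as a stack of sheets, one for each critical point. A matrix $\Sigma$ over $\ZZ[\pi]$, not necessarily square, is the boundary map of a collection of $2$- and $3$-handles in $U$. Loosening the sheets of these handles gives a Legendrian $\Lambda_\Sigma$, formally isotopic to $\Lambda$.

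\subsubsection{The h-principle}
The \emph{Cohn localisation} $\ZZ[\pi]_\Sigma$ is the universal ring under $\ZZ[\pi]$ over which $\Sigma$ is invertible \cite{Co,Sc}. Two matrices \emph{define the same localisation} if these rings are isomorphic under $\ZZ[\pi]$. Equivalently, each matrix is invertible over the localisation at the other.

\begin{thm}\label{thm:h}
Let $n\ge11$, and let $\Lambda$ be a Legendrian in any contact manifold, equipped with a chart with group $\pi$.
\begin{enumerate}
\item If $\Sigma$ and $\Theta$ define the same localisation of $\ZZ[\pi]$, then $\Lambda_\Sigma\simeq\Lambda_\Theta$ by an isotopy supported in the chart.
\item If $\Sigma$ is invertible over $\ZZ[\pi]$, then $\Lambda_\Sigma\simeq\Lambda$. If $\ZZ[\pi]_\Sigma=0$, then $\Lambda_\Sigma$ is loose.
\end{enumerate}
\end{thm}

The hypothesis in (1) is much weaker than equivalence of the chain complexes defined by $\Sigma$ and $\Theta$. For example, it holds for the $1\times1$ matrices $(2)$ and $(4)$.

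The proof applies Murphy's theorem to auxiliary two-component links, of which the stacks of sheets are satellites. This shows that loosening obeys a two-out-of-three rule and passes to direct summands. A criterion of Malcolmson and Schofield reduces every equality of localisations to these two rules.

\subsubsection{The classification}
A chart in $\RR^{2n+1}$ is called \emph{faithful} if it is given by the standard coordinates and $\pi_1(U)\to\pi_1(\Lambda)$ is an isomorphism.

\begin{prop}\label{prop:chart}
Let $n\ge11$. A closed connected spin Legendrian in $\RR^{2n+1}$ with vanishing Maslov class has a faithful chart after a Legendrian isotopy.
\end{prop}

We distinguish the Legendrians $\Lambda_\Sigma$ by sheaves. In this paper a \emph{module} is a left $\ZZ[\pi]$-module which is a vector space over a prime field, possibly of infinite dimension. Let $\cM(\Lambda)$ be the class of modules that occur as the microlocal monodromy of a compactly supported sheaf with singular support on $\Lambda$; see Section \ref{sec:bgsheaves}. This is an isotopy invariant. An $l\times k$ matrix $\Sigma$ defines a map $E^k\to E^l$ for each module $E$. Let $\cM_\Sigma$ be the class of modules for which this map is bijective.

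\begin{thm}\label{thm:sheaves}
For $\Lambda$ as in Proposition \ref{prop:chart}, equipped with a faithful chart,
\[\cM(\Lambda)\cap\cM_\Sigma\ \subset\ \cM(\Lambda_\Sigma)\ \subset\ \cM_\Sigma.\]
\end{thm}

Call $\Lambda$ \emph{full} if $\cM(\Lambda)$ contains every module. Every finitely presented group is the fundamental group of a full Legendrian; see Section \ref{sec:standard}.

\begin{cor}\label{cor:class}
Let $\Lambda$ be as in Theorem \ref{thm:sheaves} and full. The following are equivalent:
\begin{enumerate}
\item $\Lambda_\Sigma$ and $\Lambda_\Theta$ are Legendrian isotopic;
\item $\cM(\Lambda_\Sigma)=\cM(\Lambda_\Theta)$;
\item $\Sigma$ and $\Theta$ define the same localisation of $\ZZ[\pi]$.
\end{enumerate}
Moreover, $\Lambda_\Sigma$ is loose if and only if $\ZZ[\pi]_\Sigma=0$.
\end{cor}

\subsubsection{Earlier work}
The idea of inverting a prime geometrically is due to Abouzaid and Seidel \cite{AS}. Lazarev and Sylvan \cite{LS} constructed Legendrian spheres which invert a set of primes, by removing a Lagrangian disc built from a Moore space and attaching a loose handle. Fronts for these spheres were found in \cite{DLMW}. Loosening is modelled on that procedure, and for $\pi=1$ the existence statements above are in the spirit of \cite{LS}.

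Lazarev, Sylvan and Tanaka \cite{LST} showed that prime localisation of Weinstein sectors is canonical and idempotent once one allows products with cotangent bundles of discs and inverts subcritical embeddings. The new point of Theorem \ref{thm:h} is that it gives Legendrian isotopies in a fixed dimension, and does so for all Cohn localisations of group rings at matrices.

Our rule for direct summands is related to Lazarev's observation that a handle slide can make an attaching sphere loose \cite{La}. It uses a relation between Legendrian tangles of the kind studied in \cite{EV}. Cohn localisations also occur in the Legendrian contact homology of links in $\RR^3$; see \cite{CS}.

\begin{rmk}
Corollary \ref{cor:class} classifies the family $\Lambda_\Sigma$, not all Legendrians in its formal class. The chart is fixed throughout, and we do not study the dependence on it. Nor do we prove that our spheres are isotopic to those of \cite{LS}. The bound $n\ge11$ comes from general position for $3$-complexes in $U$, and we have not tried to optimise it.
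\end{rmk}

\section{Examples and computations}

\subsection{Standard embeddings}\label{sec:standard}
Let $N\subset\RR^n$ be a smooth regular neighbourhood of a finite $2$-complex with fundamental group $\pi$. Write $N=\{\eta\ge0\}$, where $0$ is a regular value of $\eta$. The graphs of $\pm\eta^{3/2}$ form the front of a Legendrian $\Lambda\cong\partial(N\times[0,1])$. It is spin, has vanishing Maslov class, and has fundamental group $\pi$.

A module $E$ defines a local system on $N$. Pull it back to the region $\{-\eta^{3/2}\le z<\eta^{3/2}\}$ and extend by zero. The resulting sheaf has singular support on $\Lambda$, and its microlocal monodromy is $E$ up to a fixed sign character. Thus $\Lambda$ is full. The same applies when $N=T^k\times D^{n-k}$ and $k\le n-2$.

\subsection{Spheres and products with tori}
Take $\Lambda=T^k\times S^{n-k}$ as above. The group ring is the unique factorisation domain $R=\ZZ[t_1^{\pm1},\dots,t_k^{\pm1}]$. The localisation $R_\Sigma$ is zero if $\Sigma$ is not square, and is $R[(\det\Sigma)^{-1}]$ otherwise. Corollary \ref{cor:class} gives the following complete list.
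\begin{itemize}
\item If $\Sigma$ is not square, or $\det\Sigma=0$, then $\Lambda_\Sigma$ is the loose Legendrian in the formal class of $\Lambda$.
\item All other $\Lambda_\Sigma$ are non-loose. Two of them are isotopic if and only if their determinants have the same irreducible factors, ignoring units and multiplicities.
\end{itemize}
For $k=0$ we obtain one Legendrian sphere for each finite set of primes, together with the loose sphere.

\section{Background}

\subsection{Loose Legendrians}
Non-compact Legendrians are assumed to be properly embedded, and all isotopies have compact support. A link is \emph{loose} if each component has a loose chart disjoint from the other components.

\begin{thm}[{\cite{Mu}; see also \cite[Chapter 7]{CE}}]\label{thm:murphy}
Let $n\ge2$.
\begin{enumerate}
\item A formal Legendrian embedding which is Legendrian outside a compact set is formally isotopic to a loose Legendrian embedding.
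\item Two loose Legendrian links which are formally isotopic are Legendrian isotopic.
\end{enumerate}
\end{thm}

Suppose that an open subset of $(x,z)$-space meets a front exactly in the product of a single zigzag with an $(n-1)$-disc. Then there is a loose chart over this subset. Indeed, the momenta dual to the disc are unconstrained, so the size condition on a loose chart holds after rescaling.

\begin{lem}\label{lem:link}
Let $K_1\sqcup K_2$ be a two-component Legendrian link. If $K_1$ is loose in the complement of $K_2$, and $K_2$ is loose when $K_1$ is forgotten, then the link is loose.
\end{lem}
\begin{proof}
Let $O$ be a compact loose chart for $K_2$. The pair $(O,O\cap K_2)$ is smoothly a standard ball pair, so a smooth isotopy in the complement of $K_2$ moves $K_1$ off $O$. Lift it to a formal isotopy. Theorem \ref{thm:murphy}(1), applied in the complement of $K_2\cup O$, gives a loose Legendrian $K_1'$ there. The link $K_1'\sqcup K_2$ is loose. By Theorem \ref{thm:murphy}(2), $K_1\simeq K_1'$ in the complement of $K_2$.
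\end{proof}

\subsection{Cohn localisation}
We allow matrices with no rows or no columns. A set $\cS$ of matrices over a ring $R$ is \emph{multiplicative} if it contains the identity matrices, and contains a block lower triangular matrix whenever it contains both diagonal blocks. Write $R_\cS$ for the localisation at all members of $\cS$.

\begin{thm}[{Malcolmson \cite{Ma}, Schofield \cite[Theorem 4.2]{Sc}}]\label{thm:malcolmson}
Let $\cS$ be multiplicative. Every matrix over $R_\cS$ has the form $f\gamma^{-1}g$, with $f,g$ over $R$ and $\gamma\in\cS$. If $f_1\gamma_1^{-1}g_1=f_2\gamma_2^{-1}g_2$, then there is an equation over $R$
\begin{equation}\label{eq:malcolmson}
\begin{pmatrix}
\gamma_1&0&0&0&g_1\\
0&\gamma_2&0&0&-g_2\\
0&0&\gamma_3&0&0\\
0&0&0&\gamma_4&g_4\\
f_1&f_2&f_3&0&0
\end{pmatrix}
=\begin{pmatrix}\gamma_5\\ f_5\end{pmatrix}\begin{pmatrix}\gamma_6&g_6\end{pmatrix}
\end{equation}
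with all $\gamma_i\in\cS$.
\end{thm}

\subsection{Sheaves}\label{sec:bgsheaves}
Let $\kk$ be a prime field. A \emph{sheaf on the front of $\Lambda$} is a bounded complex of sheaves of $\kk$-vector spaces on $(x,z)$-space whose singular support, away from the zero section, lies in
\[\{(x,z;-\lambda p,\lambda)\ :\ (x,p,z)\in\Lambda,\ \lambda>0\}.\]
We use two standard facts.

First, the trace of a Legendrian isotopy is a Legendrian over $(x,z,\text{time})$-space. Restriction of sheaves on its front to any time slice is an equivalence of categories \cite[Proposition 3.12]{GKS}.

Second, a Maslov potential and a spin structure on $\Lambda$ determine a \emph{microlocal monodromy} functor $\mu$ from sheaves on the front to complexes of local systems on $\Lambda$ \cite[Part 10]{Gu}, \cite{JT}. It is defined locally, vanishes on constant sheaves, and commutes with the equivalence induced by an isotopy.

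We define $\cM(\Lambda)$ to consist of the modules $E$ such that $\mu(G)$ is a shift of $E$ for some compactly supported sheaf $G$ on the front. We use the same spin structure on the source manifold for all embeddings. In Section \ref{sec:sheaves} we normalise $\mu$ by a fixed rank-one twist, which depends only on the chart and the spin structure.

If the endpoints of a vertical segment $\{x\}\times[a,b]$ avoid the front, put
\[C(G)=R\Gamma_c(\{x\}\times(a,b];G).\]
By the microlocal Morse lemma, this is the fibre of a natural map $G_{(x,b)}\to G_{(x,a)}$. These maps compose when segments are stacked.

\begin{lem}\label{lem:segment}
The isomorphism class of $C(G)$ is constant as the segment moves with its endpoints off the front. If the segment misses the front, then $C(G)=0$.
\end{lem}
\begin{proof}
Every non-zero covector in the singular support of $G$ has non-zero $dz$-component. Hence $G$ is non-characteristic for the family of vertical lines. The property persists after cutting $G$ off along the paths of the endpoints, since $G$ is locally constant there. The proper push-forward to the parameter interval is therefore locally constant \cite[Section 5.4]{KS}. The last statement is clear.
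\end{proof}

\section{Loosening along a box}\label{sec:loosening}

\subsection{The model plane}
Let $\kappa\subset J^1\RR$ be a doubly stabilised line. Its front is $\{z=0\}$ outside a compact set and, from left to right, has a downward zigzag followed by an upward one.

Embed $H=S^1\times S^{n-2}$ as a hypersurface in $\RR^n$. We require that near a point where $x_n$ is minimal, $H$ is a hyperplane $\{x_n=\mathrm{const}\}$. Choose a collar whose normal coordinate agrees there with $x_n$ up to a constant. Let $P\subset J^1\RR^n$ be $H\times\kappa$ over the collar and the zero section elsewhere. Then $P$ is loose.

Extend $P$ to a strict contact embedding $\iota$ of a neighbourhood of the zero section, equal to the inclusion over the complement of a compact set. Since $\iota$ commutes with $\partial_z$, it sends the plane $\{z=c,\ p=0\}$, for small $c$, to the vertical translate $P+c$.

\begin{lem}\label{lem:formal}
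If a Legendrian $\Pi$ is sufficiently close to the zero section over a ball containing the support of $\iota$, then $\iota(\Pi)$ is formally isotopic to $\Pi$. In particular, $P$ is formally isotopic to the zero section.
\end{lem}
\begin{proof}
The line $\kappa$ has rotation number zero. Choose a generic Legendrian regular homotopy $\kappa_\tau$ from the zero section to $\kappa$. Extend $H\times\kappa_\tau$ to contact immersions $\iota_\tau$ of a neighbourhood of the zero section, joining the inclusion to $\iota$.

Near each of the finitely many double points of $\kappa_\tau$, move one of the two branches in the $T^*H$-direction by a small cut-off multiple of the nowhere vanishing form $d\theta$ from $S^1$. This perturbs $\iota_\tau$ to maps which embed the zero section, and hence embed a uniform neighbourhood of its compact part. The perturbed maps are $C^1$-close to contact immersions, so their restrictions to $\Pi$ give a formal isotopy.
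\end{proof}

\subsection{Boxes and satellites}
A \emph{box} is a set $Q=\{x\in B,\ a<z<b\}$, with $B$ bounded, open and convex, and $p$ unconstrained. We call $a,b$ its \emph{levels}. It is \emph{admissible} for $\Lambda$ if $\Lambda\cap\overline Q$ is compact and disjoint from $\{z=a\}\cup\{z=b\}$.

Choose a diffeomorphism $B\times(a,b)\to\RR^n\times\RR$ of the form $(\beta(x),\zeta(x,z))$, orientation-preserving on the base and the fibres. It identifies $Q$ with $J^1\RR^n$. The \emph{pattern} $\Pi=\Lambda\cap Q$ is then proper over $\RR^n$. For a function $\chi\colon\RR^n\to(0,1]$ equal to $1$ outside a compact set, let $\Pi^\chi$ be the image of $\Pi$ under the front map $(x,z)\mapsto(x,\chi(x)z)$.

\begin{defn}
The \emph{loosening} $\Lambda_Q$ is obtained by replacing $\Pi$ with $\iota(\Pi^\chi)$, where $\chi$ is sufficiently small on a large ball.
\end{defn}

The choices can be joined by paths, and the construction works over compact families. Hence the isotopy class of $\Lambda_Q$ is well defined, and is unchanged when $\Lambda$ and $Q$ are deformed through admissible pairs. The same holds for simultaneous loosening along several disjoint boxes. By Lemma \ref{lem:formal}, loosening preserves the formal isotopy class, through a formal isotopy supported in the box.

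We need satellites with several companions. Let $K^0\subset J^1\RR^n$ be a disjoint union of graphs $j^1g_i$, and let $\Pi=\bigsqcup\Pi_i$ be a pattern. Suppose that the front of each $\Pi_i$ can be contracted towards the graph of $g_i$ by the factor $\chi$ without creating intersections. We require this for a convex set of cut-offs $\chi$ which contains $1$ and contains functions arbitrarily small on any given ball. We then say that $K^0$ \emph{carries} $\Pi$.

If a link $K$ agrees with $K^0$ outside a compact set, we can transplant the contracted patterns into standard neighbourhoods of the components of $K$. Denote the result by $K(\Pi)$. The parametric Legendrian neighbourhood theorem gives
\begin{equation}\label{eq:satellite}
K\simeq K'\quad\Longrightarrow\quad K(\Pi)\simeq K'(\Pi).
\end{equation}
A satellite of a satellite is again a satellite. Thus, if $K$ is obtained by loosening $K^0$ along some boxes, then $K(\Pi)$ is obtained by loosening $\Pi$ along the corresponding boxes. By \eqref{eq:satellite} and Theorem \ref{thm:murphy}, we may replace $P$ in the definition by any loose plane formally isotopic to the zero section, for instance a translate of $P$ in the base.

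\subsection{Three relations}
Fix an odd smooth function $\psi\colon\RR\to[-1,1]$ with $\psi'>0$ on $(-1,1)$ and $\psi=1$ on $[1,\infty)$. A \emph{crossing pattern} consists of two groups of sheets, the $1$-jets of
\[\psi(x_n)+c_i\qquad\text{and}\qquad-\psi(x_n)+c_j'.\]
Here the constants have absolute value less than $1/4$ and are distinct within each group. Over each of the half-spaces $\{x_n>1\}$ and $\{x_n<-1\}$, the two groups lie in separate boxes.

\begin{prop}\label{prop:relations}
Let $Q$ be an admissible box with levels $a<c$. The following hold by isotopies supported in $Q$.
\begin{enumerate}
\item Loosening along two sub-boxes with levels $(a,c)$, over disjoint balls, gives a Legendrian isotopic to $\Lambda_Q$.
\item Suppose that the front also avoids a level $b\in(a,c)$ over the closed base of $Q$. Take sub-boxes with levels $(a,b)$, $(b,c)$ and $(a,c)$ over three disjoint balls. Loosening along any two of them, or along all three, gives the same isotopy class.
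\item Suppose that the pattern in $Q$ is a crossing pattern. Loosening one group over $\{x_n>1\}$ gives the same class as loosening it over $\{x_n<-1\}$. Moreover, $\Lambda_Q$ is isotopic to the result of loosening both groups separately.
\end{enumerate}
\end{prop}
\begin{proof}
In each case we choose a link $K^0$ carrying the pattern. By \eqref{eq:satellite}, it suffices to prove the statement for $K^0$. Every link obtained from $K^0$ by loosenings is formally isotopic to $K^0$.

(1): Take $K^0$ to be the zero section. Both operations make it loose, so Theorem \ref{thm:murphy} applies.

(2): Take $K^0$ to consist of two horizontal planes, one in each sub-band. Loosening both planes separately gives a loose link. Suppose instead that one plane is loosened separately and the two are also loosened together. The first plane is loose in the complement of the second. The second, on its own, contains a parallel copy of $P$ and is loose. Lemma \ref{lem:link} shows that the link is loose. All the links in question are thus isotopic.

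(3): Take $K^0=K_1\sqcup K_2$, with $K_1=j^1\psi$ and $K_2=j^1(-\psi)$. It carries the pattern: where fronts from different groups meet, their slopes in the $x_n$-direction are bounded apart, and this persists for cut-offs with small gradient.

The two ways of loosening one component make it loose in the complement of the other, and are formally isotopic there. This proves the first assertion.

For the second, we show that loosening $K^0$ as a whole gives a loose link. Place the support of $\iota$ in $\{x_n>1\}$, and take $\chi=\epsilon$ on a large ball. Over the product of an $x_n$-interval with a small $(n-1)$-disc $D$, the resulting front is the product of $D$ with the following tangle. The two strands cross once, after which $K_1$ is on top. They then pass through a downward zigzag as vertical translates of each other.

At the right cusps of this zigzag, the incoming branch of $K_2$ crosses the returning branch of $K_1$. It has just crossed the incoming branch of $K_1$ as well. It therefore crosses both branches of the right cusp of $K_1$, and a Legendrian Reidemeister II move removes these two crossings. The right cusp of $K_1$ is now nested inside that of $K_2$.

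The only remaining crossing in the zigzag is near the left cusps, between the outgoing branch of $K_1$ and the returning branch of $K_2$. No strand lies between the incoming and returning branches of $K_1$. We can thus retract the right cusp of $K_1$ until it is to the left of this crossing. Now $K_1$ has a zigzag in a region of the front which misses $K_2$.

Perform this isotopy over $D$, with its time parameter cut off near $\partial D$. Every slice is embedded, so this is an isotopy of the link. It gives $K_1$ a loose chart disjoint from $K_2$. Since $K_2$ is loose on its own, Lemma \ref{lem:link} shows that the link is loose. By Theorem \ref{thm:murphy}, it is isotopic to the link with both components loosened separately.
\end{proof}

\section{The Legendrian associated to a matrix}

\subsection{Charts}
Write $x=(x',s)\in\RR^{n-2}\times\RR^2$. Let $U\subset\RR^{n-2}$ be a closed connected hypersurface, so that $\dim U=n-3\ge8$. A function $F(x,u)$, $u\in U$, \emph{generates} the set
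\[\{(x,\partial_xF,F)\ :\ d_uF=0\}.\]
This is an embedded Legendrian if $u\mapsto\partial_{x'}F(x,u)$ is an embedding for every $x$. Let $M$ be the Legendrian generated by $F_0(x,u)=\langle x',u\rangle$. It meets the Legendrian plane $\{x=0,\ z=0\}$ cleanly along a copy of $U$.

\begin{defn}\label{def:chart}
A \emph{chart} for $\Lambda$ is a contact embedding of a box
\[\{x\in B'\times B'',\ |z|<h\}\]
under which $\Lambda$ pulls back to the part of $M$ over $B'\times B''$. Here $B'\subset\RR^{n-2}$ and $B''\subset\RR^2$ are balls centred at zero, and $|F_0|<h/2$ on $B'\times B''\times U$.
\end{defn}

\begin{proof}[Proof of Proposition \ref{prop:chart}]
Choose an embedded finite $2$-complex in $\Lambda$ inducing an isomorphism on $\pi_1$. Since $\Lambda$ is spin, $T\Lambda$ is trivial over it. By the classification of stable thickenings \cite{Wa}, its regular neighbourhood is diffeomorphic to $X_0\times D^2$, where $X_0$ is a regular neighbourhood of the same complex in $\RR^{n-2}$.

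We have two Legendrian embeddings of $X_0\times D^2$: the given one, and the inclusion into the plane $\{x=0,\ z=0\}$. Their differentials differ, up to homotopy, by a map to the unitary group $\mathrm U(n)$. As $\pi_2\mathrm U(n)=0$, this map is classified by an element of $H^1(X_0;\ZZ)$, which vanishes because the Maslov class does. The h-principle for Legendrian immersions \cite{EM} gives a Legendrian regular homotopy between the two embeddings. By general position it is an isotopy near the $2$-complex. After shrinking $X_0\times D^2$ and applying an ambient contact isotopy, we may therefore assume that $\Lambda$ agrees with the plane near $X_0$.

Put $U=\partial X_0$; it carries $\pi_1(\Lambda)$ isomorphically. Along the isotropic submanifold $U$, the plane and $M$ determine transverse Lagrangian subbundles of the symplectic normal bundle. Rotating one to the other and using the isotropic neighbourhood theorem, we arrange that $\Lambda=M$ near $U$. A generic perturbation away from $U$ ensures that $\Lambda$ meets the plane only in $U$. By compactness, the part of $\Lambda$ with $|x|$ and $|z|$ small lies in $M$. Choosing first $h$ and then the radii of $B',B''$ small gives the chart.
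\end{proof}

\subsection{Layers}
Fix a chart. Let $f$ be a compactly supported function on $B'\times B''\times U$. For small $\delta>0$, the function $F_0+\delta f$ generates an embedded Legendrian in the chart. Substituting it for $M$ gives a Legendrian $\Lambda^{\delta f}\simeq\Lambda$.

A \emph{layer} is a pair $W=(W_-,W_+)$ of compact codimension-zero submanifolds of $U$ with $W_-\subset\operatorname{int}W_+$. A \emph{defining function} is a function $\varphi$ on $U$ with regular values $\pm1$ and $W_\pm=\{\varphi\le\pm1\}$. The defining functions of a layer form a convex set.

Given a list $\mathbf W=(W^1,\dots,W^r)$ of layers, choose defining functions $\varphi_i$ and distinct points $s_i\in B''$. Choose $f$ with $f(x,\cdot)=\varphi_i$ for $x$ near $(0,s_i)$. The box with levels $\pm\delta$ over a sufficiently small ball around $(0,s_i)$ is admissible for $\Lambda^{\delta f}$. Let $\Lambda(\mathbf W)$ be the loosening along these $r$ boxes.

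Configuration spaces of points in a $2$-disc are connected, and $\delta$ and the radii can be chosen uniformly along any path of the other choices. Thus $\Lambda(\mathbf W)$ depends only on the unordered list of ambient isotopy classes of the layers.

Write $\mathbf W\sim\mathbf W'$ if, for every further list $\mathbf V$, we have $\Lambda(\mathbf W,\mathbf V)\simeq\Lambda(\mathbf W',\mathbf V)$ by an isotopy supported in the chart. This equivalence relation is compatible with concatenation of lists.

\begin{lem}\label{lem:layers}
\begin{enumerate}
\item We have $(W,W)\sim(W)$. A layer which is a product collar is equivalent to the empty list.
\item For strictly nested $W_0\subset W_1\subset W_2$, any two of the layers $(W_0,W_1)$, $(W_1,W_2)$, $(W_0,W_2)$ form a list equivalent to the list of all three.
\item Suppose that $W_1$ and $W_2$ are obtained from $W_0$ by attaching two mutually disjoint families of handles, and $W_{12}$ by attaching both. Then
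\[(W_0,W_1)\sim(W_2,W_{12}),\qquad(W_0,W_{12})\sim\big((W_0,W_1),(W_0,W_2)\big).\]
Here collars are added so that all inclusions are strict.
\end{enumerate}
\end{lem}
\begin{proof}
A product collar has a defining function with no critical values in $[-1,1]$, so its pattern is empty. For the rest of (1) and for (2), choose $f$ independent of $s$ near a point, with the relevant submanifolds as sublevel sets. Apply Proposition \ref{prop:relations}(1) and (2), placing the boxes of $\mathbf V$ elsewhere.

For (3), choose a Morse defining function $\varphi$ for $(W_0,W_{12})$ with distinct critical values, adapted to the handles. Its critical points in the layer fall into two groups, and no gradient-like trajectory joins one group to the other. As in \cite[Theorem 4.1]{Mi}, there is a function $\nu$ from the layer to $[0,1]$, constant along trajectories, equal to $0$ near the first group and $1$ near the second. For increasing diffeomorphisms $\rho_1,\rho_2$ of $[-1,1]$ fixed near the ends, the function
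\[(1-\nu)\,\rho_1\circ\varphi+\nu\,\rho_2\circ\varphi\]
is again a defining function with the same critical points. We can thus move the critical values of the two groups independently.

Do so along a segment in $B''$ parallel to the $x_n$-axis. After rescaling, we can arrange that the critical values are the functions defining a crossing pattern. Over a thin neighbourhood of the segment, the sheets in the layer are graphs of functions $g_i(x',s)$, with the required values at $x'=0$.

Interpolate from $g_i(x',s)$ to $g_i(0,s)$, using a cut-off supported in $|x'|<\epsilon$. This changes $g_i$ and $\partial_{x_n}g_i$ by $O(\epsilon)$. Sheets of nearly equal height have $x_n$-slopes bounded apart, so the interpolation is a Legendrian isotopy. We obtain a crossing pattern in a smaller box. On the side where the first group is lower, its layer is $(W_0,W_1)$. On the other side, its layer is $(W_2,W_{12})$. Both assertions follow from Proposition \ref{prop:relations}(3).
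\end{proof}

\subsection{Layers from matrices}
A finite CW complex $Y$ of dimension at most $3$ with a map to $U$ has a thickening $N(Y)\subset U$, with one handle for each cell. Since $\dim U\ge8$, general position makes it unique up to ambient isotopy. A subcomplex $Y'\subset Y$ gives a layer $(N(Y'),N(Y))$, which we abbreviate to $(Y',Y)$. The following is standard; compare \cite{Wa}.

\begin{lem}\label{lem:thick}
Suppose that a map of such pairs is a simple homotopy equivalence on both members and commutes up to homotopy with the maps to $U$. Then the two layers are ambient isotopic.
\end{lem}
\begin{proof}
Let the map go from $(Y',Y)$ to $(Z',Z)$. By general position, isotope $N(Y')$ into the interior of $N(Z')$ in the given homotopy class. The spines have codimension at least $3$, so the region between the two boundaries is an h-cobordism. Its torsion vanishes, and the s-cobordism theorem lets us assume $N(Y')=N(Z')$. Next isotope the remaining handles of $N(Y)$ into $N(Z)$, keeping $N(Y')$ fixed as a set. The tracks of their cores have dimension at most $4$, so they generically miss the spine of $N(Y')$ and can be made isotopies. Apply the s-cobordism theorem once more.
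\end{proof}

Fix an embedded finite $2$-complex $X\subset U$ inducing an isomorphism on $\pi_1$. The homotopy fibre of the retraction $X\vee\bigvee^kS^2\to X$ is simply connected, with $\pi_2=\ZZ[\pi]^k$. Each row of an $l\times k$ matrix $\Sigma$ therefore specifies a $3$-cell together with an extension of the retraction over it. We obtain a complex
\[Y_\Sigma=\Big(X\vee\bigvee\nolimits^kS^2\Big)\cup(l\text{ three-cells}),\]
mapped to $U$ through its retraction to $X$. For a module $E$, the cellular cochain complex of $(Y_\Sigma,X)$ is $\Sigma\colon E^k\to E^l$.

\begin{defn}
We identify $\Sigma$ with the layer $(X,Y_\Sigma)$, and put $\Lambda_\Sigma=\Lambda(\Sigma)$.
\end{defn}

The \emph{elementary operations} add a left multiple of one row to another, add a right multiple of one column to another, permute rows or columns, or change their signs.

\begin{prop}\label{prop:matrices}
\begin{enumerate}
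\item Elementary operations and $\Sigma\mapsto\Sigma\oplus1$ preserve the equivalence class of $\Sigma$. The $0\times0$ matrix is equivalent to the empty list, and $(\Sigma,\Sigma)\sim(\Sigma)$.
\item If $\Xi=\left(\begin{smallmatrix}\Sigma&0\\ C&\Theta\end{smallmatrix}\right)$, then any two of $\Sigma,\Theta,\Xi$ form a list equivalent to $(\Sigma,\Theta,\Xi)$.
\item We have $(\Sigma\oplus\Theta)\sim(\Sigma,\Theta)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1): A row operation changes the $3$-cells by a slide, a reordering or a change of orientation. A column operation is induced by a simple self-equivalence of $X\vee\bigvee S^2$ over $X$. The complex $Y_{\Sigma\oplus1}$ collapses to $Y_\Sigma$. Apply Lemmas \ref{lem:thick} and \ref{lem:layers}(1).

(2): We have $X\subset Y_\Sigma\subset Y_\Xi$. By Lemma \ref{lem:layers}(2), it suffices to show that $(Y_\Sigma,Y_\Xi)\sim(X,Y_\Theta)$. Attach to both $Y_\Sigma$ and $Y_\Xi$ one new $3$-cell cancelling each $2$-cell of $\Sigma$. These cells are attached to $Y_\Sigma$, so by Lemma \ref{lem:layers}(3) the class of the layer is unchanged. The enlarged pair has matrices
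\[\begin{pmatrix}1\\ \Sigma\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&0\\ \Sigma&0\\ C&\Theta\end{pmatrix}.\]
Use the first block of rows to clear $\Sigma$ and $C$, and collapse the cancelling cells. These operations preserve the subcomplex. By Lemma \ref{lem:thick}, the layer is isotopic to $(Z,Z\cup_XY_\Theta)$, where $Z$ is the wedge of $X$ with some $3$-spheres. Another application of Lemma \ref{lem:layers}(3) identifies its class with that of $(X,Y_\Theta)$.

(3): Since $Y_{\Sigma\oplus\Theta}=Y_\Sigma\cup_XY_\Theta$, this is Lemma \ref{lem:layers}(3).
\end{proof}

\section{From localisations to isotopies}

\subsection{Saturated sets of matrices}
\begin{prop}\label{prop:saturated}
Let $\cS$ be a set of matrices over a ring $R$ with the following properties.
\begin{enumerate}
\item[(a)] It contains the identity matrices and is closed under elementary operations.
\item[(b)] If it contains two of the following three matrices, then it contains the third: a block triangular matrix and its two diagonal blocks.
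\item[(c)] If it contains $\Sigma\oplus\Theta$, then it contains $\Sigma$ and $\Theta$.
\end{enumerate}
Then $\cS$ contains every matrix over $R$ which is invertible over $R_\cS$.
\end{prop}
\begin{proof}
\emph{Step 1: products.} The matrix $\left(\begin{smallmatrix}A&0\\-1&B\end{smallmatrix}\right)$ is related to $AB\oplus1$ by elementary operations. By (a) and (b), if two of $A,B,AB$ lie in $\cS$, then so does the third.

Moreover, if $AB$ and $BC$ lie in $\cS$, then so does $B$. Indeed, $\cS$ contains the first of the following matrices, and elementary operations turn it into the second:
\[\begin{pmatrix}AB&0\\ B&BC\end{pmatrix},\qquad\begin{pmatrix}0&-ABC\\ B&0\end{pmatrix}.\]
Now use (c).

\emph{Step 2: if $\gamma\in\cS$ and $f\gamma^{-1}g$ is an identity matrix over $R_\cS$, then $\left(\begin{smallmatrix}\gamma&g\\ f&0\end{smallmatrix}\right)\in\cS$.} Apply Theorem \ref{thm:malcolmson} with $(f_1,\gamma_1,g_1)=(f,\gamma,g)$ and $f_2=\gamma_2=g_2=1$. Replace the bottom right block on the left of \eqref{eq:malcolmson} by $-1$. The resulting matrix equals
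\[\begin{pmatrix}\gamma_5&0\\ f_5&1\end{pmatrix}\begin{pmatrix}\gamma_6&g_6\\0&-1\end{pmatrix},\]
which lies in $\cS$ by Step 1. Its third block row contains only $\gamma_3$, and its fourth block column contains only $\gamma_4$. By (b) we may delete the third and fourth block rows and columns, obtaining
\[\begin{pmatrix}\gamma&0&g\\0&1&-1\\ f&1&-1\end{pmatrix}\in\cS.\]
Subtract the second block row from the third. The second block column then contains only an identity block, and deleting it with its row proves the claim.

\emph{Step 3.} Suppose that $\Theta$ is invertible over $R_\cS$, and write $\Theta^{-1}=f\gamma^{-1}g$. Put $B=\left(\begin{smallmatrix}\gamma&g\\ f&0\end{smallmatrix}\right)$. By Step 2, both
\[(1\oplus\Theta)B=\begin{pmatrix}\gamma&g\\ \Theta f&0\end{pmatrix}\qquad\text{and}\qquad B(1\oplus\Theta)=\begin{pmatrix}\gamma&g\Theta\\ f&0\end{pmatrix}\]
lie in $\cS$, where the identity blocks have the appropriate sizes. Step 1 gives first $B\in\cS$ and then $1\oplus\Theta\in\cS$. Hence $\Theta\in\cS$.
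\end{proof}

\subsection{Proof of Theorem \ref{thm:h}}
Fix $\Sigma$, and let
\[\cS=\{\Theta\ :\ (\Sigma,\Theta)\sim(\Sigma)\}.\]
Proposition \ref{prop:matrices}(1) shows that $\Sigma\in\cS$ and that (a) holds.

For (b), let $A,B,C$ be a block triangular matrix and its diagonal blocks, in some order, with $A,B\in\cS$. By Proposition \ref{prop:matrices}(2),
\[(\Sigma,C)\sim(\Sigma,A,B,C)\sim(\Sigma,A,B)\sim(\Sigma).\]
For (c), suppose that $A\oplus B\in\cS$. Then $(\Sigma)\sim(\Sigma,A,B)$ by Proposition \ref{prop:matrices}(3), and so
\[(\Sigma,A)\sim(\Sigma,A,B,A)\sim(\Sigma,A,B)\sim(\Sigma).\]
The same applies to $B$.

A matrix which is invertible over $\ZZ[\pi]_\Sigma$ is invertible over $\ZZ[\pi]_\cS$, so it lies in $\cS$ by Proposition \ref{prop:saturated}. If $\Sigma$ and $\Theta$ define the same localisation, applying this twice gives
\[(\Sigma)\sim(\Sigma,\Theta)\sim(\Theta).\]
This proves (1).

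An invertible matrix defines the same localisation as the $0\times0$ matrix, whose Legendrian is $\Lambda$. The zero ring is the localisation at the $0\times1$ matrix. The layer of that matrix has one handle, so its pattern is a single sheet, and loosening it creates a loose chart. Thus (2) follows from (1). \qed

\section{Sheaves on a loosened Legendrian}\label{sec:sheaves}

\subsection{The complex carried by a layer}
Fix a faithful chart. For a complex of local systems $E$ on $U$, let $G_{E,F}$ be the push-forward along $U$ of $E\otimes\kk_{\{z\ge F(x,u)\}}$. This is a sheaf on the front generated by $F$, with stalks
\[(G_{E,F})_{(x,z)}=R\Gamma(\{u:F(x,u)\le z\};E).\]
The microlocal monodromy of $G_{E,F_0}$ is $E$, up to a shift and a fixed rank-one local system on $U$. Since $\pi_1(U)=\pi_1(\Lambda)$, we can normalise $\mu$ so that this local system is trivial.

\begin{lem}\label{lem:fourier}
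Let $G$ be a sheaf on the front of $M$ in a slice $B'\times\{s\}\times(-h,h)$. There is a distinguished triangle $G_{E,F_0}\to G\to G'$ on this slice, where $E$ is a complex of local systems on $U$ and $G'$ is constant.
\end{lem}
\begin{proof}
Let $V$ be the vector space with coordinates $(x',z)$. The singular support of $G$ consists of positive multiples of the covectors $\xi_u=(-u,1)$, at points with $z=\langle x',u\rangle$ and $x'\perp T_uU$. These covectors annihilate the Euler vector field. As the slice is convex, $G$ extends to a conic sheaf on $V$ with the same bound on its singular support.

Take the Fourier--Sato transform. By \cite[Theorem 5.5.5]{KS}, its singular support over $V^*\setminus\{0\}$ lies in the conormal bundle of the cone $\Gamma=\bigcup_u\RR_{>0}\xi_u$. Away from the origin it is thus a complex of local systems on $\Gamma\cong U\times\RR_{>0}$. Hence it is an extension of a sheaf supported at the origin by a complex of local systems on $\Gamma$, extended by zero.

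Sheaves supported at the origin are the transforms of constant sheaves. The transform of $\kk_{\{\xi_u\ge0\}}$ is a fixed shift of the constant sheaf on the open ray through $\xi_u$. By base change, the transform of $G_{E,F_0}$ is the same shift of $E$ on $\Gamma$, extended by zero. Transforming back proves the lemma.
\end{proof}

Let $Q$ be the box used to define $\Lambda_\Sigma$. For a sheaf $G$ on the front of $\Lambda^{\delta f}$ or of $\Lambda_\Sigma$, write $C_Q(G)$ for the complex of a vertical segment joining the levels of $Q$. By Lemma \ref{lem:segment}, it does not depend on the base point.

\begin{lem}\label{lem:complex}
Suppose that $\mu(G)$ is a shift of a module $E$. Then $C_Q(G)=0$ if and only if $E\in\cM_\Sigma$.
\end{lem}
\begin{proof}
We may assume that $f(x,\cdot)$ is the defining function $\varphi$ on a neighbourhood of the closed base of $Q$. Choose a path in $B''$ from a point $s_0$ over which $f$ vanishes to a point $s_1$ just outside the base of $Q$, such that the slices along the path miss $Q$. Along this path, the front is the trace of a compactly supported Legendrian isotopy in the slices, generated by $F=F_0+\delta f$.

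On the slice $s_0$ we have the triangle of Lemma \ref{lem:fourier}. Its local system is a shift of $E$, since $\mu$ vanishes on constant sheaves. By \cite{GKS} the triangle extends along the path, with first term a shift of $G_{E,F}$ and last term constant. Evaluate at $(0,s_1)$. Up to a shift we obtain
\[C_Q(G)\cong R\Gamma(\{\varphi\le1\},\{\varphi\le-1\};E)\cong R\Gamma(Y_\Sigma,X;E).\]
This is the complex $\Sigma\colon E^k\to E^l$.
\end{proof}

\subsection{The effect of loosening}
Choose $\varphi$ Morse with distinct critical values. For a small base, the pattern consists of graphs with disjoint fronts. We identify $Q$ with $J^1\RR^n$ so that these are horizontal planes $z=c_1,\dots,c_r$, in increasing order. Take $\chi=\epsilon$ on a large ball. Over this ball the loosened pattern is $\bigcup_i(P+\epsilon c_i)$.

The next argument is the usual proof that a zigzag admits no interesting sheaves \cite{STZ}, applied to the whole stack.

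\begin{lem}\label{lem:vanish}
Every sheaf $G$ on the front of $\Lambda_\Sigma$ satisfies $C_Q(G)=0$.
\end{lem}
\begin{proof}
Consider a line parallel to the $x_n$-axis which first meets $H$ in its flat part. Over this line, the front of $P$ is horizontal until it reaches a downward zigzag. The loosened pattern lies in a thin neighbourhood of that front.

Over the middle of the zigzag, choose points $q_0,q_1,q_2,q_3$ from top to bottom which separate the three thickened branches. The segment from $q_2$ to $q_0$ can be slid past the right cusp, with its endpoints off the front, until it misses the front. The segment from $q_3$ to $q_1$ can similarly be slid past the left cusp. By Lemma \ref{lem:segment}, both composites of two consecutive maps in
\[G_{q_0}\to G_{q_1}\to G_{q_2}\to G_{q_3}\]
are isomorphisms. Hence all three maps are isomorphisms. Finally, the segment from $q_1$ to $q_0$ slides back along the incoming branch to a segment crossing the entire flat stack.
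\end{proof}

\begin{lem}\label{lem:extend}
If $G$ is a sheaf on the front of $\Lambda^{\delta f}$ with $C_Q(G)=0$, then there is a sheaf on the front of $\Lambda_\Sigma$ which agrees with $G$ outside a compact subset of the front projection of $Q$.
\end{lem}
\begin{proof}
In the box, $G$ is pulled back from the $z$-axis and is described by a complex of representations of a finite linear quiver. Over a field, such a complex is a direct sum of shifted interval modules, with possibly infinite multiplicities. The condition $C_Q(G)=0$ excludes the intervals which reach exactly one end of the axis. So $G$ is the sum of a constant sheaf and shifts of the sheaves $\kk_{\{c_i\le z<c_j\}}$. It suffices to modify each of the latter.

Take the two sheets $z=\epsilon c_i$ and $z=\epsilon c_j$ over a ball containing the support of $\iota$. Close them up by a cusp edge over a larger ball. This gives a standard Legendrian unknot $S$ inside a convex domain for $\iota$. Contact scaling shrinks $S$ within that domain, so $\iota(S)$ is also a standard unknot. By \cite{GKS}, its front carries a compactly supported sheaf $D$ of microlocal rank one.

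Over a spherical shell outside the support of $\iota$, the front of $\iota(S)$ consists of the two horizontal sheets. The regions above and below them connect to infinity, so $D$ vanishes there. The shell is simply connected. After a shift, $D$ is therefore isomorphic to $\kk_{\{\epsilon c_i\le z<\epsilon c_j\}}$ over the shell. Glue $D$ inside the shell to $\kk_{\{\chi c_i\le z<\chi c_j\}}$ outside it. This sheaf has singular support on the loosened pattern and agrees with $\kk_{\{c_i\le z<c_j\}}$ outside a compact set.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:sheaves} and Corollary \ref{cor:class}}
If $E\in\cM(\Lambda_\Sigma)$, then $E\in\cM_\Sigma$ by Lemmas \ref{lem:vanish} and \ref{lem:complex}.

Conversely, let $E\in\cM(\Lambda)\cap\cM_\Sigma$. By isotopy invariance, $E$ is the monodromy of a compactly supported sheaf $G$ on the front of $\Lambda^{\delta f}$. Lemma \ref{lem:complex} gives $C_Q(G)=0$, and Lemma \ref{lem:extend} gives a compactly supported sheaf on the front of $\Lambda_\Sigma$. Its monodromy is again $E$, because it can be read off on a copy of $U$ away from $Q$. This proves Theorem \ref{thm:sheaves}.

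Now suppose that $\Lambda$ is full, so that $\cM(\Lambda_\Sigma)=\cM_\Sigma$. In Corollary \ref{cor:class}, (1) implies (2) by invariance, and (3) implies (1) by Theorem \ref{thm:h}.

Assume (2), and put $R=\ZZ[\pi]_\Sigma$. The left $R$-modules
\[R\otimes\mathbb Q,\qquad R/qR,\qquad\{r\in R:qr=0\}\qquad(q\text{ prime})\]
all lie in $\cM_\Sigma=\cM_\Theta$. Hence the two-term complex defined by $\Theta$ over $R$ becomes acyclic after taking the derived tensor product over $\ZZ$ with any prime field. It is therefore acyclic, which means that $\Theta$ is invertible over $R$. Exchanging $\Sigma$ and $\Theta$ proves (3).

Finally, if $\ZZ[\pi]_\Sigma=0$ then $\Lambda_\Sigma$ is loose by Theorem \ref{thm:h}. If $\Lambda_\Sigma$ is loose, then Theorem \ref{thm:murphy} shows that it is isotopic to the loose Legendrian $\Lambda_{(0)}$, since both are formally isotopic to $\Lambda$. The implication from (1) to (3) gives $\ZZ[\pi]_\Sigma=0$. \qed

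\end{document}
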